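\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyr}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyr}{"58}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\fq}{\mathfrak q}
\newcommand{\ff}{\mathfrak f}
\newcommand{\eps}{\varepsilon}
\newcommand{\ex}{\mathrm e}
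\newcommand{\leg}[2]{\Bigl(\frac{#1}{#2}\Bigr)}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\corank}{corank}

\begin{document}

\title[The Poonen--Rains law for hyperelliptic Jacobians]{The Poonen--Rains law for hyperelliptic Jacobians branched over dense sets of integers or primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every fixed genus $g\ge2$, we determine the distribution of the $2$-Selmer groups of the Jacobians of $y^2=(x-a_1)\cdots(x-a_{2g+1})$, as the $a_i$ range over the integers up to $H$ and $H\to\infty$. After removing the rational $2$-torsion, it is the distribution predicted by Poonen and Rains. The same holds when the $a_i$ are confined to an arbitrary dense subset of the integers or of the primes. As applications, more than $20\%$ of these Jacobians have rank zero, and their $2^\infty$-Selmer corank is even half of the time.
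\end{abstract}

\maketitle

\section{Introduction}

Let $J$ be an abelian variety over $\Q$, and put
\[
d(J)=\dim\Sel_2(J)-\dim J(\Q)[2]=\rank J(\Q)+\dim\Sha(J)[2],
\]
with dimensions taken over $\F_2$. After \cite{PR}, we say that a family ordered by height obeys the \emph{Poonen--Rains law} if, for each $d\ge0$, the proportion of its members with $d(J)=d$ tends to
\[
P_d=\prod_{j\ge0}(1+2^{-j})^{-1}\prod_{j=1}^d\frac2{2^j-1}.
\]
Thus $P_0=0.2097\ldots$ and $P_1=0.4194\ldots$. Proving this law in natural families is a central problem of arithmetic statistics. The best known results include the following.
\begin{itemize}
\item Heath-Brown \cite{HB} proved it for the odd square-free twists of $y^2=x^3-x$.
\item Kane \cite{Kane}, building on Swinnerton-Dyer \cite{SD}, treated the quadratic twists of most elliptic curves with full rational $2$-torsion.
\item Smith \cite{Sm2} treated many more twist families, including those of elliptic curves with no rational point of order two.
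\item For all elliptic curves, and for the Jacobians of all odd degree hyperelliptic curves of given genus, Bhargava--Shankar \cite{BS} and Bhargava--Gross \cite{BG} proved that $\#\Sel_2$ has the predicted mean $3$. The distribution is unknown in these families.
\end{itemize}

This paper concerns families with full rational $2$-torsion, so we describe that case in more detail. The model result is the following.

\begin{theorem}[Kane]
Let $E/\Q$ be an elliptic curve with full rational $2$-torsion and no rational cyclic subgroup of order four. Then the twists of $E$ by square-free integers obey the Poonen--Rains law.
\end{theorem}

When the $2$-torsion is rational, the Selmer group is the kernel of a matrix of Legendre symbols between the primes of bad reduction. In a twist family these primes can be varied one at a time. When the moduli vary, the bad primes divide the values of a polynomial, and changing one of them changes the others. Sieve methods still control the symbols between the smaller primes, and this suffices for upper bounds. Yu \cite{Yu} showed that $\#\Sel_2$ has bounded mean in the two-parameter family of elliptic curves with full $2$-torsion. Koymans, Pagano and Sofos \cite{KPS} bounded the moments for twists by the values of a polynomial. Koymans and Smith \cite{KS} found the order of magnitude of the moments in geometric families whose torsion module is constant. The last two papers leave the symbols involving the largest primes uncontrolled, and so cannot give the distribution. Koymans and Smith describe the control that this would require as ``usually infeasible''.

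We obtain the exact distribution in the universal such family of hyperelliptic Jacobians. Let $g\ge2$ and $n=2g+1$. For $a\in\Z^n$ with distinct coordinates, let $J_a$ be the Jacobian of
\[
y^2=(x-a_1)(x-a_2)\cdots(x-a_n).
\]
Every hyperelliptic curve of genus $g$ over $\Q$ whose Weierstrass points are all rational has such a model. The family therefore has $2g-1$ moduli. Our method also allows the branch points to be restricted.

\begin{definition}
Let $\kappa>0$ and $[H]=\{1,\dots,H\}$. A set $\cA\subseteq[H]$ is \emph{$\kappa$-dense} if either $|\cA|\ge\kappa H$, or $\cA$ consists of primes and $|\cA|\ge\kappa H/\log H$.
\end{definition}

\begin{theorem}\label{main}
Fix $g\ge2$, $d\ge0$ and $\kappa>0$. As $H\to\infty$, uniformly for $\kappa$-dense sets $\cA\subseteq[H]$,
\[
\frac{\#\{a\in\cA^{n}:\ a_i\text{ distinct},\ \dim\Sel_2(J_a)=2g+d\}}{|\cA|^{n}}=P_d+o(1).
\]
\end{theorem}

\begin{remark}
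Taking $\cA=[H]$ gives the Poonen--Rains law for the whole family. Nothing is assumed about the distribution of $\cA$ in residue classes. For example, the multiples of a fixed $c\ge1$ give the law for the curves $y^2=c\prod(x-a_i)$.
\end{remark}

\begin{remark}
We use one recent result, the zero-free half-plane $\Re s>7/8$ for Dirichlet $L$-functions \cite{OAI}. It enters only through Proposition \ref{qrh}. The argument needs four branch points that vary independently, so it does not apply when $g=1$. We make no claim about the moments of $\#\Sel_2$, which can be dominated by sets of density zero \cite{KS}.
\end{remark}

\subsection*{Ranks of Jacobians with restricted branch points}

Since $\rank J(\Q)\le d(J)$, Theorem \ref{main} has consequences for Mordell--Weil groups.

\begin{theorem}\label{ranks}
In the setting of Theorem \ref{main}, the following hold as $H\to\infty$.
\begin{enumerate}
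\item The proportion of $a$ with $J_a(\Q)$ finite and $\Sha(J_a)[2]=0$ tends to $P_0$.
\item The proportion with $\rank J_a(\Q)\le1$ is eventually greater than $0.629$.
\item The proportion with $\rank J_a(\Q)\ge g$ is at most $O(2^{-g(g-1)/2})+o(1)$, with an absolute implied constant.
\item The proportion for which $\Sel_{2^\infty}(J_a)$ has even corank tends to $1/2$.
\end{enumerate}
\end{theorem}

For instance, if $p_1,\dots,p_5$ are random primes up to $H$, then for large $H$ the Jacobian of $y^2=(x-p_1)\cdots(x-p_5)$ has finitely many rational points with probability above $1/5$. Part (3) says that in large genus nearly all of these curves satisfy Chabauty's condition.

\section{Preliminaries and Outline of the Proof}

\subsection{Preliminaries}

Write $f(x)=\prod(x-a_i)$, $J=J_a$ and $d(a)=d(J_a)$. An \emph{edge} is a set $e=\{i,j\}$ with $i<j$. Put $\Delta_e=a_i-a_j$ and $\Delta=\prod_e\Delta_e$. Hilbert symbols $(\cdot,\cdot)_v$ take values in $\F_2$. If $p$ is odd and $x\in\Q_p^\times$ has even valuation, then $[x/p]\in\F_2$ is $0$ if $x$ is a square and $1$ otherwise.

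Let $V\subset\F_2^n$ be the space of vectors of even weight. It has dimension $2g$, and the dot product is nondegenerate on it. We identify each edge with its indicator vector. The edges span $V$, and $e\cdot e'=1$ exactly when $e$ and $e'$ share one vertex. In that case we call them \emph{adjacent} and write $e\sim e'$.

For $K=\Q$ or $\Q_v$, put $V(K)=V\otimes K^\times/K^{\times2}$. This group, written additively, consists of the tuples $z=(z_1,\dots,z_n)$ of square classes with trivial product. We use the standard description of $2$-descent \cite{Sch}. There is an injection $J(K)/2J(K)\to V(K)$. It sends a $K$-rational divisor $\sum_k(X_k-\infty)$, with no $X_k$ a Weierstrass point, to $(\prod_k(x(X_k)-a_i))_i$. It sends $(a_i,0)-\infty$ to
\[
\mathbf t_i=\sum_{k\ne i}\{i,k\}\otimes(a_i-a_k).
\]
Its image $W_v\subset V(\Q_v)$ has half the dimension of $V(\Q_v)$: this is $g$ for $v=\infty$, $3g$ for $v=2$, and $2g$ otherwise. The group $\Sel_2(J)$ consists of the $z\in V(\Q)$ that lie in every $W_v$.

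Define
\[
\fq_v(z)=\sum_{i<j}(z_i,z_j)_v+\sum_i(z_i,f'(a_i))_v.
\]
This is a quadratic form on $V(\Q_v)$, with nondegenerate alternating polar form $\langle z,z'\rangle_v=\sum_i(z_i,z_i')_v$. Hilbert reciprocity gives $\sum_v\fq_v(z)=0$ for $z\in V(\Q)$. The isotropy below is an explicit form of results in \cite{PR} and \cite{BG}.

\begin{lemma}\label{iso}
The form $\fq_v$ vanishes on $W_v$. Moreover, $W_v$ is a locally constant function on the set of $a\in\Q_v^n$ with distinct coordinates.
\end{lemma}

\begin{proof}
The cosets of $2J(\Q_v)$ are open, hence Zariski dense. So each contains a class $X_1+\dots+X_g-g\infty$ with the $X_k$ non-Weierstrass and the $x(X_k)$ distinct. Put $u=\prod(x-x(X_k))$. Then $f=r^2+uh$ with $\deg r<g$, $\deg h=g+1$ and $(u,r)=1$, and the class maps to $z=((-1)^gu(a_i))_i$.

Consider the vectors $t_i=(\alpha+\beta r/u)(a_i)$, where $\alpha,\beta$ are polynomials with $2\deg\alpha\le g-1$ and $2\deg\beta\le g-2$. They form a space of dimension $g$, because $\alpha u+\beta r$ has degree less than $n$ and vanishes only if $\alpha=\beta=0$. We have
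\[
\sum_i\frac{u(a_i)t_i^2}{f'(a_i)}=\sum_i\frac{(u\alpha^2+2r\alpha\beta-h\beta^2)(a_i)}{f'(a_i)}=0,
\]
since the polynomial in the numerator has degree at most $n-2$. Thus $\sum z_it_i^2/f'(a_i)$ has Witt index $g$. Its discriminant does not depend on $z$, so its isometry class is the same for all $z\in W_v$. The difference between its Hasse invariants at $z$ and at the trivial class is $\fq_v(z)$, which therefore vanishes.

If $a$ moves slightly, $f$ remains a square in $\Q_v[x]/(u)$, and the square classes of the $u(a_i)$ do not change. Hence $z$ remains in $W_v$. As $\dim W_v$ is constant, so is $W_v$ near $a$.
\end{proof}

Call an odd prime $p$ \emph{simple} if $p\,\|\,\Delta$. Then $p\mid\Delta_e$ for a unique edge $e=e_p$.

\begin{lemma}\label{local}
If $p\nmid2\Delta$, then $W_p$ consists of the unramified classes. Let $p$ be simple, with $e_p=\{i,j\}$, and put $c_p=\prod_{k\notin e_p}(a_i-a_k)$. Consider the $z\in V(\Q_p)$ whose valuation vector modulo $2$ is a multiple $\eps_p(z)e_p$ of $e_p$. On this subspace put
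\[
\ell_p(z)=[z_iz_j/p]+\eps_p(z)[c_p/p].
\]
Then $W_p=\ker\ell_p$, and $\fq_p=(1+\eps_p)\ell_p$ on the subspace.
\end{lemma}

\begin{proof}
Suppose $p\nmid 2f'(a_k)$, and let $(x,y)$ be a non-Weierstrass point over a finite extension of $\Q_p$. Then $x-a_k$ has even valuation. Indeed, if its valuation is negative, all $n$ factors of $y^2$ have that valuation; if it is positive, the other factors are units. Taking norms, $z_k$ has even valuation for all $z\in W_p$. Comparing dimensions gives the first assertion. For simple $p$, it follows that $W_p$ lies in the stated subspace.

We have $\eps_p(\mathbf t_i)=1$ and $\ell_p(\mathbf t_i)=\fq_p(\mathbf t_i)=0$. For unramified $z$, both $\fq_p(z)$ and $\langle\mathbf t_i,z\rangle_p$ equal $\ell_p(z)$. This proves the formula for $\fq_p$. By Lemma \ref{iso}, the unramified part of $W_p$ lies in $\ker\ell_p$. Hence $W_p\subseteq\ker\ell_p$, and both have dimension $2g$.
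\end{proof}

Let $w\ge2$ be an integer. Call $a$ \emph{tame} if $p^w\nmid\Delta$ for $p\le w$ and $p^2\nmid\Delta$ for $p>w$. By Lemma \ref{iso} and compactness, there is a multiple $M_w$ of $8\prod_{p\le w}p^w$, with no prime factor above $w$, such that for tame $a$ the spaces $W_p$ with $p\le w$ depend only on $a\bmod M_w$. The space $W_\infty$ depends only on the order of the $a_i$ in $\R$.

The next lemma compares three maximal isotropic subspaces, as in \cite{KMR1}.

\begin{lemma}\label{parity}
Let $a$ be tame, and let $m_{ij}$ be the largest divisor of $|a_i-a_j|$ with no prime factor at most $w$. Then
\[
(-1)^{d(a)}=\rho(a)\prod_{i<j}\mu(m_{ij})\leg{-1}{m_{ij}}\prod_{k\ne i,j}\leg{a_i-a_k}{m_{ij}},
\]
where $\rho(a)=\pm1$ depends only on $a\bmod M_w$ and on the order of the $a_i$.
\end{lemma}

\begin{proof}
Work in $\bigoplus_{v\mid2\Delta\infty}V(\Q_v)$, with the form $\fq=\sum\fq_v$. Let $W=\bigoplus W_v$, and let $G$ be the image of $V\otimes\langle-1,\ p\mid2\Delta\rangle$. Both are maximal isotropic, of even dimension, and $G\cap W\cong\Sel_2(J)$.

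The class $\xi=((-1)^gf'(a_i))_i$ lies in $G$, and $\fq'=\fq+\langle\cdot,\xi\rangle$ is the form $\sum_v\sum_{i<j}(z_i,z_j)_v$. Let $W'$ be the direct sum of $V\otimes\langle-1,2\rangle\subset V(\R)\oplus V(\Q_2)$ and the unramified subspaces at the odd primes. It is maximal isotropic for $\fq'$, and $\dim(G\cap W')=4g$.

The involution $\iota(z)=z+\langle z,\xi\rangle\xi$ fixes $G$ and satisfies $\fq\circ\iota=\fq'$. So $G$, $W$ and $\iota W'$ are maximal isotropic for $\fq$. Such subspaces fall into two families, and two lie in the same family exactly when their intersection has even codimension in each. Therefore
\[
\dim(G\cap W)\equiv\dim(W\cap\iota W')\pmod2.
\]
Both forms vanish on $W\cap W'$, so $\xi\in(W\cap W')^\perp=W+W'$. Write $\xi=\xi_1+\xi_2$ accordingly. For $z\in W'$, we have $\iota z\in W$ exactly when either $z\in W\cap W'$, or $z\in\xi_2+(W\cap W')$ and $\langle\xi_1,\xi_2\rangle=1$. Hence
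\[
d(a)\equiv\dim(W\cap W')+\langle\xi_1,\xi_2\rangle\pmod 2.
\]
The right side is a sum of one term for $\{2,\infty\}$ and one for each odd $p\mid\Delta$. Each term depends only on the corresponding $W_v$ and on the local class of $\xi$. The places $v=\infty$ and $v\le w$ give $\rho(a)$. At a simple prime with $e_p=\{i,j\}$ we may take $\xi_1=\mathbf t_i$. The term is then $2g-1+[f'(a_i)f'(a_j)c_p/p]\equiv1+[-c_p/p]$, as required.
\end{proof}

\begin{proposition}\label{qrh}
If $\chi$ is a non-principal Dirichlet character of modulus at most $H^2$ and $x\le H$, then $\sum_{p\le x}\chi(p)\ll x^{7/8}(\log H)^2$.
\end{proposition}

\begin{proof}
By \cite[Theorem 1.1]{OAI}, no Dirichlet $L$-function vanishes in $\Re s>7/8$. The bound follows from the explicit formula \cite[Chapter 5]{IK} and partial summation.
\end{proof}

The next inequality follows from $k$ applications of Cauchy--Schwarz; see \cite{BNS,Gow}.

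\begin{lemma}[Box inequality]\label{box}
Let $\Phi,F_1,\dots,F_k$ be $[-1,1]$-valued functions on a product of $k$ finite sets, with $F_i$ independent of the $i$-th variable. Then
\[
|\E\,\Phi F_1\cdots F_k|^{2^k}\le\|\Phi\|_\square^{2^k}:=\E_{x^0,x^1}\prod_{\omega\in\{0,1\}^k}\Phi(x_1^{\omega_1},\dots,x_k^{\omega_k}).
\]
\end{lemma}

Finally, let $\Omega$ be a uniformly random alternating $\nu\times\nu$ matrix over $\F_2$. The count of such matrices by rank \cite[Chapter 15]{MS} gives
\begin{equation}\label{alt}
\PP(\corank\Omega=d)\to2P_d\qquad(\nu\to\infty,\ \nu\equiv d\bmod2).
\end{equation}

\subsection{Outline of the argument}

We divide the prime factors of the $\Delta_e$ into tiny, medium and large ones. There are only boundedly many large primes. Sections \ref{sbil} and \ref{sequi} show that the Legendre symbols involving a medium prime are equidistributed, subject only to the obvious relations. Statements of this kind for the prime factors of a single integer appear in \cite{Kane,Sm1}.

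We prove nothing about the symbols between two large primes. They cannot be ignored, since changing a few entries of a matrix can change its corank. However, such a symbol enters the Selmer matrix only when its primes lie on adjacent edges. It then depends on just three of the $a_i$, so the box inequality in four variables removes it.

What remains is a correlation between sixteen functions of Selmer matrices. We show that it vanishes by flipping symbols between medium primes on the edges $\{1,2\}$ and $\{1,3\}$, and on the edges $\{1,2\}$ and $\{1,4\}$. Only one of the sixteen matrices feels both kinds of flip. Section \ref{smix} shows that its corank responds to random flips like that of a random alternating matrix. This step is related to the Markov chains of \cite{SD,KMR2}. It determines the law of $d(a)$ given its parity, and Section \ref{send} deals with the parity.

\section{Reducing to a Doubled Configuration}

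From now on the coordinates of $a$ are independent and uniform in a $\kappa$-dense set $\cA$. Fix $w$, and fix $\delta>0$ with $(n+4)^2\sqrt\delta<1/400$. Implied constants may depend on $g,\kappa,w,\delta$, and all estimates are uniform in $\cA$. Put
\[
L=\log\log H,\qquad Y=\exp(L^3).
\]
Any fixed positive power of $Y$ eventually exceeds any fixed power of $2^{L^2}\log H$. A prime $p$ is \emph{tiny} if $p\le Y$, \emph{medium} if $Y<p\le H^{\delta^2}$, and \emph{large} otherwise.

\begin{definition}
An integer $m$ with $0<|m|\le H$ is \emph{regular} if:
\begin{enumerate}
\item $p^2\nmid m$ for every $p>Y$;
\item $m$ has at most $L^{1/2}$ tiny prime divisors, and its $Y$-smooth part is at most $\exp(L^4)$;
\item the number of its medium prime divisors is within $L^{2/3}$ of $L$;
\item the product of these is at most $H^{\delta^{3/2}}$;
\item $m$ has at least two prime divisors greater than $H^\delta$.
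\end{enumerate}
\end{definition}

Let $N\le n+4$. We say that $a\in[H]^N$ has a \emph{collision} if two coordinates agree, or if a prime $p>Y$ divides two of the $\binom N2$ differences. This happens for $O(H^N/Y)$ tuples, hence with probability $o(1)$. For a graph $\Gamma$ on $N$ vertices, let $\cG_\Gamma$ be the set of $a$ without collision such that $\Delta_e$ is regular for every edge $e$ of $\Gamma$. For the complete graph on $n$ vertices we write $\cG$, and $\cG^*$ denotes the set of tame elements of $\cG$.

\begin{lemma}\label{good}
The quantity $\limsup_{H}\sup_{\cA}\PP(a\notin\cG^*)$ tends to $0$ as $\delta\to0$ and $w\to\infty$.
\end{lemma}

\begin{proof}
Here the constants depend only on $g$ and $\kappa$. For a uniform $m\in[H]$, conditions (1)--(3) fail with probability $o(1)$, by the Markov and Tur\'an--Kubilius inequalities. The logarithm of the $x$-smooth part of $m$ has mean $O(\log x)$. So, outside probability $O(\sqrt\delta)$, condition (4) holds and the $H^\delta$-smooth part is at most $H^{\sqrt\delta}$. The integers $sq\le H$, with $s\le H^{\sqrt\delta}$ and $q$ prime or $1$, number $O(\sqrt\delta H)$. Thus $m$ is irregular with probability $O(\sqrt\delta)+o(1)$.

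For $m\ge1$ we have $\PP(|a_1-a_2|=m)\ll m/(\varphi(m)H)$, trivially or by Brun's sieve. By Cauchy--Schwarz, $\Delta_e$ is irregular with probability $O(\delta^{1/4})+o(1)$.

A residue class modulo $p^k\le\sqrt H$ has probability $O(p^{-k})$, trivially or by Brun--Titchmarsh. Hence tameness fails at a tiny prime with probability $\ll\sum_{p>w}p^{-2}+\sum_pp^{-w/n^2}$.
\end{proof}

Let $a\in\cG_\Gamma$. We label each prime $q>Y$ dividing a $\Delta_e$ by its \emph{slot}, that is, by $e$ and the position of $q$ in increasing order. The largest prime of each $\Delta_e$ is its \emph{anchor}, and the others are \emph{free}. Let $\cP_e$ be the set of medium slots on $e$, and $\cP=\bigcup_e\cP_e$. Let $s_e$ be the $Y$-smooth part of $|\Delta_e|$, let $\Sigma$ be the set of primes dividing $2\prod s_e$, and put $M=M_w\prod s_e^2$.

\begin{definition}
The \emph{frame} $\ff(a)$ consists of the signs of the $\Delta_e$, the numbers $s_e$, the class $a\bmod M$, and the numbers of medium and of large slots on each edge. The \emph{record} $R(a)$ consists of the frame and the following \emph{bits}:
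\begin{enumerate}
\item[(I)] $[u/q]$, for each free $q$ and each $u\in\{-1\}\cup\Sigma$;
\item[(II)] $[p/q]$, for each unordered pair of distinct free primes of which at least one is medium, the pair being ordered by a fixed rule on slots with $p$ medium;
\item[(III)] $[(a_i-a_k)/p]$, for each medium $p$ on an edge $\{i,j\}$ and each vertex $k\ne i,j$.
\end{enumerate}
A frame with arbitrary values assigned to its bits is also called a record.
\end{definition}

By quadratic reciprocity, the type I bits of $q$ are equivalent to its class in $\prod_{v\in\Sigma}\Z_v^\times/\Z_v^{\times2}$, and they convert $[p/q]$ into $[q/p]$. There are $O(L^2)$ bits. The following is proved in Section \ref{sequi}.

\begin{proposition}[Equidistribution of records]\label{equi}
Let $\Psi$ be a function on records with $|\Psi|\le1$, and let $\overline\Psi(\ff)$ be its mean over the records with frame $\ff$. Then, uniformly in $\Psi$,
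\[
\E\,1_{\cG_\Gamma}(a)\Psi(R(a))=\E\,1_{\cG_\Gamma}(a)\overline\Psi(\ff(a))+o(1).
\]
\end{proposition}

Now let $a\in\cG^*$. By Lemma \ref{local}, $\Sel_2(J)$ lies in the space $U$ of elements
\[
z=z_0+\sum_e\tau_e\,e\otimes\Delta_e+\sum_{q\text{ free}}x_q\,e_q\otimes q,
\qquad z_0\in V\otimes\langle-1,\Sigma\rangle,\quad\tau_e,x_q\in\F_2.
\]
We identify $z$ with its coordinates $(z_0,\tau,x)$, so that $U$ depends only on the frame. Put $x_q=0$ for anchors. For a prime $q>Y$ on $e=\{i,j\}$ we have $\eps_q(z)=\tau_e+x_q$, and
\begin{equation}\label{lq}
\ell_q(z)=[z_{0,i}z_{0,j}/q]+\sum_{e'\sim e}\tau_{e'}[\Delta_{e'}/q]+\sum_{q':\,e_{q'}\sim e}x_{q'}[q'/q]+\eps_q(z)[c_q/q].
\end{equation}
For medium $p$, the congruence $a_i\equiv a_j\pmod p$ turns this into
\begin{equation}\label{lp}
\ell_p(z)=[u_e/p]+\sum_{k\notin e}(\tau_{ij}+\tau_{ik}+\tau_{jk}+x_p)[(a_i-a_k)/p]+\sum_{q:\,e_q\sim e}x_q[q/p].
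\end{equation}
Here $u_e=\pm z_{0,i}z_{0,j}$, with a sign that depends only on $e$ and $\tau$ and is $+$ when $\tau=0$.

Formula \eqref{lp} makes sense for any record $R$ with this frame. It defines a linear map $\ell_R=(\ell_p)_{p\in\cP}:U\to\F_2^\cP$. We also write $\eps=(\eps_p)_{p\in\cP}$.

Let $T\subset U$ be the span of the $\mathbf t_m$. In coordinates it does not depend on $a$. On $T$ we have $x=0$, and $\tau$ maps $T$ isomorphically onto the $2g$-dimensional space of \emph{cuts}, the vectors with $\tau_{ij}+\tau_{ik}+\tau_{jk}=0$ for all $i,j,k$. For $z=\mathbf t_m$, the class $z_iz_j$ is $(a_m-a_i)(a_m-a_j)$ if $m\notin e$, and $\prod_{k\notin e}(a_m-a_k)$ if $m\in e$. Hence $\ell_R$ vanishes on $T$ whatever the values of the bits.

Let $U_0(a)$ be the space of $z\in U$ that lie in $W_v$ for $v\in\Sigma\cup\{\infty\}$ and for all large $v\mid\Delta$. Then $T\subseteq U_0(a)$, and
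\[
\Sel_2(J_a)=U_0(a)\cap\ker\ell_{R(a)}.
\]

Next we define flips, for any graph $\Gamma$. Let $e\sim e'$, and let $\alpha,\beta\in\F_2^\cP$ have even weight and be supported on $\cP_e$ and $\cP_{e'}$ respectively. The \emph{flip} $\alpha\wedge\beta$ adds $\alpha_p\beta_q$ to the type II bit of $\{p,q\}$, for all $p\in\cP_e$ and $q\in\cP_{e'}$. We identify it with the alternating matrix $\alpha\beta^T+\beta\alpha^T$. Let $\cF$ be the additive group generated by the flips. By \eqref{lp} and the evenness of the weights,
\begin{equation}\label{flip}
\ell_{R+S}=\ell_R+S\eps\qquad(S\in\cF).
\end{equation}

The information that we cannot control is the following. Let $D(a)$ list the number of large primes on each edge, the symbols $\bigl(\frac{a_i-a_k}Q\bigr)$ for large $Q$ on $\{i,j\}$ and $k\ne i,j$, and the symbols $\bigl(\frac{Q'}Q\bigr)$ for large $Q,Q'$ on adjacent edges. The primes are again labelled by position. This is defined for every $a$ with distinct coordinates, and takes $O(1)$ values.

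\begin{lemma}\label{frozen}
For $a\in\cG^*$, the conditions at $\Sigma\cup\{\infty\}$ depend only on the frame and the type I bits. The space $U_0(a)$ depends only on $D(a)$ and the orbit $R(a)+\cF$.
\end{lemma}

\begin{proof}
For $v\in\Sigma\cup\{\infty\}$, the frame determines $W_v$ and the local classes of the $\Delta_e$. The type I bits determine those of the free primes. This proves the first assertion. The local classes of the anchors are then known too, and reciprocity gives $[u/Q]$ for all $u\in\langle-1,\Sigma\rangle$ and all large $Q$.

Take $q=Q$ large in \eqref{lq}. Given $D(a)$, the only terms not yet determined are the $[p/Q]$ with $p$ medium and $e_p\sim e_Q$. If $Q$ is free, this is a bit that no flip changes. If $Q$ is the anchor of $e$, use reciprocity and
\[
[Q/p]=[\Delta_e/p]+[\pm s_e/p]+\sum_{q\text{ free on }e}[q/p].
\]
The right side is determined by the record. A flip changes an even number of its terms.
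\end{proof}

Fix $d_0\ge0$ and put
\[
\phi(d)=1_{d=d_0}-2P_{d_0}1_{d\equiv d_0\ (\mathrm{mod}\ 2)},
\]
so that $|\phi|\le1$. Call a record $R$ \emph{$D$-realizable} if there is $a'\in\cG^*$ with $D(a')=D$ and $R\in R(a')+\cF$. In that case put
\[
d_D(R)=\dim\bigl(U_0(a')\cap\ker\ell_R\bigr)-2g,\qquad\phi_D(R)=\phi(d_D(R)).
\]
By Lemma \ref{frozen}, this does not depend on $a'$. For other $R$ put $\phi_D(R)=0$.

A \emph{random pair} on $e$ is the sum of two independent uniformly chosen basis vectors of $\F_2^{\cP_e}$. For $1\le i\le t$, choose independent random pairs $\alpha_i,\alpha_i'$ on $\{1,2\}$, $\beta_i$ on $\{1,3\}$, and $\beta_i'$ on $\{1,4\}$. For $\sigma,\sigma'\in\F_2^t$ put
\begin{equation}\label{SS}
S_\sigma=\sum_i\sigma_i\,\alpha_i\wedge\beta_i,\qquad S'_{\sigma'}=\sum_i\sigma'_i\,\alpha'_i\wedge\beta'_i.
\end{equation}
The following is proved in Section \ref{smix}.

\begin{proposition}[Mixing]\label{mix}
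For every $D$, with the box norm taken in the two variables $\sigma$ and $\sigma'$,
\[
\lim_{t\to\infty}\limsup_{H\to\infty}\sup_\cA\ \E\,1_{\cG^*}(a)\,\bigl\|\phi_D(R(a)+S_\sigma+S'_{\sigma'})\bigr\|_\square=0.
\]
\end{proposition}

Granting these two propositions, we can remove the large primes.

\begin{proposition}\label{given}
We have $\E\,1_{\cG^*}(a)\phi(d(a))=o(1)$.
\end{proposition}

\begin{proof}
Put $\Phi_D(a)=1_{\cG^*}(a)\phi_D(R(a))$. The expectation equals $\sum_D\E\,1_{D(a)=D}\Phi_D(a)$, a sum of $O(1)$ terms. The event $D(a)=D$ is a conjunction of conditions, each involving at most three coordinates. So its indicator is a product $F_1F_2F_3F_4$ with $F_i$ independent of $a_i$. Lemma \ref{box} in $a_1,\dots,a_4$, followed by H\"older's inequality in the other variables, gives
\begin{equation}\label{doubled}
\bigl|\E\,1_{D(a)=D}\Phi_D(a)\bigr|^{16}\le\E\prod_{\omega\in\{0,1\}^4}\Phi_D(a^\omega).
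\end{equation}
Here $a_{1'},\dots,a_{4'}$ are four new independent variables, and $a^\omega$ is obtained from $a$ by replacing $a_i$ with $a_{i'}$ whenever $\omega_i=1$.

Let $\Gamma$ be the graph on these $n+4$ vertices with all edges except the four $\{i,i'\}$. Apart from collisions, the product in \eqref{doubled} is supported on $\cG_\Gamma$. There it is a function of the $\Gamma$-record, which determines each $R(a^\omega)$ and whether $a^\omega$ is tame. By Proposition \ref{equi}, we may add $S_\sigma+S'_{\sigma'}$ to this record and average over the random pairs and over $\sigma,\sigma'$, with error $o(1)$.

The flip $S_\sigma$ affects only the factors with $\omega=0$ and $\omega=(0,0,0,1)$. The flip $S'_{\sigma'}$ affects only those with $\omega=0$ and $\omega=(0,0,1,0)$. So the average over $\sigma,\sigma'$ has the form
\[
1_{\cG^*}(a)\,\E_{\sigma,\sigma'}\,\phi_D(R(a)+S_\sigma+S'_{\sigma'})\,G(\sigma)G'(\sigma'),\qquad|G|,|G'|\le1.
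\]
Apply Lemma \ref{box} with $k=2$, and then Proposition \ref{mix}.
\end{proof}

\section{Applying the Bilinear Method}\label{sbil}

This section bounds an exponential sum over products of primes. On the minor arcs we separate a prime factor and apply Cauchy--Schwarz, following Vinogradov and Montgomery--Vaughan \cite{MV}. Write $\ex(x)=e^{2\pi ix}$.

\begin{lemma}\label{fourier}
Let $r\ge2$, and let $I_1,\dots,I_r\subseteq(Y,H]$ be intervals, with $I_{r-1},I_r\subseteq(H^\delta,H]$. Let $\chi_1,\dots,\chi_{r-1}$ be Dirichlet characters of modulus at most $H$, not all principal. Put $F(m)=\prod_{j<r}\chi_j(q_j)$ if $m=q_1\cdots q_r$ with primes $q_1<\dots<q_r$ and $q_j\in I_j$. Put $F(m)=0$ otherwise. If $H^{1/2}\le X\le H$, $b\le H^{\delta/200}$ and $(c,b)=1$, then
\[
\sup_{\theta\in\R}\Bigl|\sum_{\substack{m\le X\\ m\equiv c\ (\mathrm{mod}\ b)}}F(m)\ex(\theta m)\Bigr|\ll\frac Xb\,Y^{-1/40}.
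\]
\end{lemma}

\begin{proof}
For a Dirichlet character $\chi$ put $Z(\theta,\chi)=\sum_{m\le X}F(m)\chi(m)\ex(\theta m)$. We first show that if $(h,k)=1$ and $|\theta-h/k|\le k^{-2}$, then
\begin{equation}\label{typeII}
Z(\theta,\chi)\ll X\bigl(k^{-1}+kX^{-1}+H^{-\delta}\bigr)^{1/2}(\log H)^2.
\end{equation}
We may assume $k\le X$. Write $m=m'q_r$ and restrict $q_r$ to $(K,2K]$, where $H^\delta\le K\le XH^{-\delta}$. Apply Cauchy--Schwarz in $q_r$, and extend $q_r$ to all integers of this range. For each pair of values of $m'$, the remaining conditions confine $q_r$ to an interval. So the square of this part of the sum is
\[
\ll X\sum_{0\le l\le X/K}\min(K,\|\theta l\|^{-1})\ll X\Bigl(\frac X{Kk}+1\Bigr)(K+k)\log H.
\]
Summing over dyadic $K$ gives \eqref{typeII}.

Put $K_0=H^{\delta/50}$, and detect the congruence by additive characters. Suppose that no $\theta+j/b$ lies within $K_0/X$ of a fraction with denominator at most $K_0$. Then Dirichlet's theorem and \eqref{typeII} give the bound $XK_0^{-1/2}(\log H)^2$, which suffices.

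Otherwise $\theta=h/k+\beta$, where $b\mid k$, $k\le bK_0$ and $|\beta|\le K_0/X$; this fraction need not be reduced. Any term with $(m,k)>1$ has $m$ divisible by a prime $q\mid k$ with $q>Y$ and $q\nmid b$. These terms contribute $O(X\log H/(bY))$. The other terms sum to $\sum_{\chi\bmod k}\gamma_\chi Z(\beta,\chi)$, with $|\gamma_\chi|\le1/\varphi(b)$.

If $\chi$ is non-principal, fix $m'$ and sum over $q_r$, which runs through the primes of an interval. Proposition \ref{qrh} and partial summation give
\[
Z(\beta,\chi)\ll K_0(\log H)^2\sum_{m'\le XH^{-\delta}}(X/m')^{7/8}\ll K_0XH^{-\delta/8}(\log H)^2.
\]
These characters contribute $\ll K_0^2XH^{-\delta/8}(\log H)^3$ in total, which suffices.

Let $\chi$ be principal, and choose $j$ with $\chi_j$ non-principal. If $|\beta|X\le Y^{1/16}$, sum over $q_j$ in the same way. Since $q_j>Y$, we get $Z(\beta,\chi)\ll XY^{1/16-1/8}(\log H)^2$. If $|\beta|X>Y^{1/16}$, apply \eqref{typeII} to $\beta$ with the denominator $\lfloor1/|\beta|\rfloor$. This gives $Z(\beta,\chi)\ll XY^{-1/32}(\log H)^2$. As $1/\varphi(b)\ll(\log H)/b$, the lemma follows.
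\end{proof}

\section{Equidistribution of Legendre Symbols}\label{sequi}

We now prove Proposition \ref{equi}. Expand $\Psi$ in characters of the bits. There are $2^{O(L^2)}$ of these for each frame, and $|\cA|\gg H/\log H$. So it is enough to show that, for any choice of a nontrivial character $\psi_\ff$ for each frame $\ff$,
\begin{equation}\label{goal}
\sum_\ff\Bigl|\sum_{\substack{a\in\cA^N\cap\cG_\Gamma\\ \ff(a)=\ff}}\psi_\ff(R(a))\Bigr|\ll H^NY^{-1/50}.
\end{equation}
Each frame falls under one of three cases.
\begin{enumerate}
\item[(A)] The character involves a bit attached to a large slot.
\item[(B)] Case (A) fails, and the character involves no bit of type III. Choose a medium slot attached to a bit that it involves, and call this slot \emph{released}.
\item[(C)] Case (A) fails, and the character involves a bit of type III. Release the medium slot of one such bit.
\end{enumerate}
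In case (A) no slot is released.

We divide the sum into \emph{cells}. A cell specifies the frame, the primes in all unreleased medium slots, and the class of $a$ modulo $MB$, where $B$ is the product of these primes. We keep only the cells that contain a point of $\cG_\Gamma$. By regularity and the choice of $\delta$, we have $MB\le H^{\delta/200}$ for large $H$.

Let $n_e$ be the product of $s_e$ and the specified primes on $e$. Fix the $n_e$, the signs and the numbers of slots. The corresponding cells have distinct classes modulo $MB$, and $n_e\mid\Delta_e$ on all of them. So their densities sum to at most $1/\operatorname{lcm}(n_e)$. Writing $\tau(k)$ here for the number of divisors of $k$, we obtain
\begin{equation}\label{cells}
\sum_{\text{cells}}(MB)^{-N}\ll L^{O(1)}\sum_{k\le H}\frac{\tau(k)^{N^2}}k\ll(\log H)^{O(1)}.
\end{equation}

We now drop the condition that $a$ has no collision, allowing Legendre symbols to vanish. Each $a$ is still counted in at most one cell, so the total error is $O(H^N/Y)$. Membership of a cell is then a congruence modulo $MB$ together with a separate condition on each $\Delta_e$. By \eqref{cells}, it suffices to bound the sum over each cell by
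\begin{equation}\label{cell}
O\bigl((H/MB)^NY^{-1/40}\bigr).
\end{equation}

\subsection{When the character is in case (A) or (B)}

On a cell, the bits that involve only specified medium primes are constant. In case (A), the character is therefore a constant times $\prod_Q\bigl(\frac{u_Q}Q\bigr)$, over the free large slots. Each $u_Q$ is a square-free integer dividing $MB$, and some $u_Q\ne1$. In case (B), quadratic reciprocity shows that the character is a constant times $\bigl(\frac uq\bigr)$, where $q$ is the released prime and $u\ne1$ is a square-free integer dividing $MB$.

In both cases the summand is a product of functions of one or two coordinates. Let $e=\{i,j\}$ be an edge carrying a non-principal character, and fix the coordinates other than $a_i$ and $a_j$. What remains is
\[
\sum_{a_i,a_j}G(a_i)G'(a_j)F\bigl(\pm(a_i-a_j)/n_e\bigr).
\]
Here $G$ and $G'$ are bounded by $1$, and each is supported on one class modulo $MB$ in $[H]$. The function $F$ is as in Lemma \ref{fourier}: its primes are the large primes on $e$, preceded in case (B) by the released prime. The position of the released prime and condition (4) only confine it to an interval. The anchor carries no character.

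The argument of $F$ lies in a fixed class modulo $b=MB/n_e$. This class is reduced, because the cell contains a point of $\cG_\Gamma$. Apply Lemma \ref{fourier} with $X=H/n_e$. By Fourier inversion and Parseval's identity, the sum is
\[
\ll\|G\|_2\|G'\|_2\,\frac H{MB}\,Y^{-1/40}\ll\Bigl(\frac H{MB}\Bigr)^2Y^{-1/40}.
\]
This gives \eqref{cell}.

\subsection{When the character is in case (C)}

Suppose that the bit $[(a_i-a_k)/p]$ occurs, where the released prime $p$ lies on $\{i,j\}$. Then $p=p(a_i,a_j)$ is a function of $a_i-a_j$. Fix the coordinates other than $a_i,a_j,a_k$. The average of the summand over the three remaining progressions has the form
\[
\E\leg{a_i-a_k}{p(a_i,a_j)}G_1(a_i,a_j)G_2(a_i,a_k)G_3(a_j,a_k),\qquad|G_1|,|G_2|,|G_3|\le1.
\]
We may take $G_1$ to vanish when $p\mid B$, since that is a collision. Apply Lemma \ref{box} in $a_i,a_j$, and H\"older's inequality in $a_k$. The fourth power of the average is at most
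\[
\E_{a_i^0,a_i^1,a_j^0,a_j^1}\prod_{u,v\in\{0,1\}}|G_1(a_i^u,a_j^v)|\cdot\Bigl|\E_{a_k}\prod_{u,v\in\{0,1\}}\leg{a_i^u-a_k}{p(a_i^u,a_j^v)}\Bigr|.
\]
The prime $p(a_i^0,a_j^0)$ divides one of the other three differences with probability $O(1/Y)$. If it does not, the inner product has mean zero over a period of at most $H^{4\delta^2}$ steps of the progression. That progression has more than $H^{1/2}$ terms. So the whole expression is $O(1/Y)$. This gives \eqref{cell}, and proves Proposition \ref{equi}. \qed

\section{Mixing of the Selmer Rank}\label{smix}

We prove Proposition \ref{mix}. First we show that vectors satisfying almost all the conditions at medium primes are evenly spread. Then we treat random alternating matrices, and finally we compare the two situations.

Call $z\in U$ \emph{balanced} if $|\E_{p\in\cP_e}(-1)^{\eps_p(z)}|\le L^{-1/8}$ for every edge $e$. Call a record $R$ \emph{generic} if every $z\in U\setminus T$ for which $\ell_R(z)$ has weight at most $L^{1/2}$ is balanced. Let $K^+(R)$ be the space of $z\in\ker\ell_R$ satisfying the conditions at $\Sigma\cup\{\infty\}$.

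\begin{lemma}\label{generic}
The probability that $a\in\cG^*$ and $R(a)$ is not generic is $o(1)$. The probability that $a\in\cG^*$ and $\dim K^+(R(a))>d_1$ is $O(2^{-d_1})+o(1)$.
\end{lemma}

\begin{proof}
By Proposition \ref{equi}, we may fix the frame and take the bits to be independent and uniform. Consider the events $\ell_R(z)=\lambda$, where $\lambda$ has weight at most $L^{1/2}$. There are $\exp(O(L^{1/2}\log L))$ choices for $\lambda$, $z_0$, $\tau$ and the $x_Q$ with $Q$ large. Fix them. We sum over $(x_p)_{p\in\cP}$ according to the set $E$ of edges on which this vector is nonzero. Let $E'$ be the set of edges adjacent to some edge of $E$.

Condition on all bits except those of type II between two medium slots. By \eqref{lp}, $\ell_R(z)$ is uniform on a coset of a subspace. The annihilator of this subspace consists of the $u\in\F_2^\cP$ with $u_px_q=u_qx_p$ whenever $e_p\sim e_q$. Choose one medium $q$ with $x_q=1$ on each edge of $E$. The values $u_q$ at these slots determine $u$ on all edges of $E'$. Hence the conditional probability satisfies
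\begin{equation}\label{prob}
\PP(\ell_R(z)=\lambda)\le2^{n^2}\prod_{e\in E'}2^{-|\cP_e|}.
\end{equation}

Suppose $E$ contains every edge. By Hoeffding's inequality, the proportion of vectors $(x_p)$ for which $z$ is unbalanced is $O(\exp(-L^{3/4}/3))$. By \eqref{prob}, their total contribution obeys the same bound.

Suppose $E$ is nonempty and omits an edge. The adjacency graph on edges is regular, so $|E'|\ge|E|$. Equality would make $E$ closed under walks of length two. This is impossible, as the graph is connected and contains a triangle. So $|E'|>|E|$, and by \eqref{prob} the contribution is at most $2^{-L+O(L^{2/3})}$.

Suppose $E$ is empty and $z\notin T$. We find an edge $e$ on which the $\ell_p(z)$ are independent and uniform. If $x_Q=1$ for some large $Q$, take $e\sim e_Q$ and use the bits $[p/Q]$. If $\tau_{ij}+\tau_{ik}+\tau_{jk}=1$ for some $i,j,k$, take $e=\{i,j\}$ and use bits of type III. Otherwise $x=0$ and $\tau$ is a cut, so after subtracting an element of $T$ we have $z=z_0\ne0$. Then some $u_e$ is not a square, and we use bits of type I. In each case the probability is at most $2^{-L+L^{2/3}}$. A union bound now proves the first assertion.

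For generic $R$, every element of $K^+(R)\setminus T$ has $E$ equal to the set of all edges. We bound the expected number of such elements. Fix $\tau$ and $x$. Since the edges span $V$, the type I bits make the localization of $z$ at $\Sigma\cup\{\infty\}$ uniform on a coset of
\[
V\otimes\prod_{v\in\Sigma}\Z_v^\times/\Z_v^{\times2}.
\]
As $z_0$ varies, each coset occurs exactly once. This group and $\bigoplus_{v\in\Sigma\cup\{\infty\}}W_v$ both have dimension $2g(|\Sigma|+1)$. So the probabilities of satisfying the local conditions sum to $1$ over $z_0$. Now apply \eqref{prob}, which is conditional on the type I bits, and sum over the $O(2^{|\cP|})$ choices of $\tau$ and $x$. The expected number is $O(1)$, and Markov's inequality completes the proof.
\end{proof}

\begin{lemma}\label{model}
Let $\Omega$ be a uniformly random alternating $\nu\times\nu$ matrix. Define $S_\sigma$ and $S'_{\sigma'}$ by \eqref{SS}, using independent uniform vectors of $\F_2^\nu$. Then
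\[
\limsup_{\nu\to\infty}\E\,\bigl\|\phi(\corank(\Omega+S_\sigma+S'_{\sigma'}))\bigr\|_\square^4\le2(5/8)^t.
\]
\end{lemma}

\begin{proof}
Put $\psi=\phi\circ\corank$. By translation invariance, the expectation equals
\[
\E\,\psi(\Omega)\psi(\Omega+S)\psi(\Omega+S')\psi(\Omega+S+S'),
\]
where $S$ and $S'$ are independent copies of $S_\sigma$ with $\sigma$ uniform. If $\xi$ is a nonzero linear form on alternating matrices, then $\xi(\alpha\wedge\beta)$ is a bilinear form in $\alpha,\beta$ of some rank $r\ge2$. Therefore
\[
0\le\E(-1)^{\xi(S)}=\Bigl(\frac{1+2^{-r}}2\Bigr)^t\le(5/8)^t.
\]
For fixed $S$, expand $\psi(\Omega)\psi(\Omega+S)$ in characters and average over $S'$. Then expand $\psi$ and average over $S$. By Parseval's identity, the expectation is at most
\[
\E_S\bigl(\E_\Omega\,\psi(\Omega)\psi(\Omega+S)\bigr)^2+(5/8)^t\le\sum_\xi\widehat\psi(\xi)^4+2(5/8)^t.
\]
The function $\widehat\psi$ is constant on orbits of $\mathrm{GL}_\nu(\F_2)$, and the least size of a nonzero orbit tends to infinity. So Parseval's identity gives $\max_{\xi\ne0}|\widehat\psi(\xi)|\to0$. Also $\widehat\psi(0)\to0$, by \eqref{alt} and the definition of $\phi$. Hence $\sum_\xi\widehat\psi(\xi)^4\to0$.
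\end{proof}

\begin{lemma}\label{compare}
Fix $t$ and $d$. Uniformly for generic $D$-realizable records $R$ with $d_D(R)=d$, the average over the random pairs satisfies
\[
\E\,\bigl\|\phi_D(R+S_\sigma+S'_{\sigma'})\bigr\|_\square^4\le\frac{(5/8)^t}{P_d}+o(1).
\]
\end{lemma}

\begin{proof}
Let $a'$ realize $R$. Put $U_0=U_0(a')$, let $\ell$ be the restriction of $\ell_R$ to $U_0$, and put $K=\ker\ell$. Write $\mathbf1$ for the all-ones vector. We claim that
\begin{equation}\label{recip}
(\mathbf1+\eps(z))\cdot\ell(z)=0\qquad(z\in U_0).
\end{equation}
For $R=R(a')$ this is the reciprocity law $\sum_v\fq_v(z)=0$, by Lemmas \ref{iso} and \ref{local}. It persists under \eqref{flip}, because each $S\in\cF$ is alternating and satisfies $S\mathbf1=0$.

Polarizing \eqref{recip} gives $\ell(U_0)\subseteq\eps(K)^\perp$. By genericity, $\eps$ is injective on $K$. The space $U_0$ is cut out of $U$ by $2g(|\Sigma|+1)$ equations, together with one for each large prime, so $\dim U_0\ge|\cP|$. Comparing dimensions, we conclude that
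\begin{equation}\label{image}
\ell(U_0)=\eps(K)^\perp.
\end{equation}

Let $\cE\subset\F_2^\cP$ be the space of vectors of even weight on each $\cP_e$. It is orthogonal to $\eps(T)$. Let $k_1,\dots,k_d$ be a basis of $K$ modulo $T$. By genericity, the $\eps(k_l)$ define independent linear forms on $\cE$. Let $\cE_0$ be their common kernel. Since $\cE$ is spanned by vectors of weight two, $\cE_0$ has a complement $\cE_1$ spanned by $d$ such vectors. Let $\pi:\cE\to\cE_0$ be the projection along $\cE_1$.

By \eqref{image}, there is a linear map $\zeta:\cE_0\to U_0$ with $\ell\circ\zeta$ the identity. After adding combinations of the $k_l$, we may assume that $\eps(\zeta\cE_0)$ is orthogonal to $\cE_1$. Then
\[
\Lambda(\gamma,\gamma')=\eps(\zeta\pi\gamma)\cdot\gamma'
\]
is an alternating form on $\cE$, by \eqref{recip}.

List the random pairs as $\gamma_1,\dots,\gamma_{4t}$. Their \emph{Gram data} are the elements $\gamma_j\cdot\eps(k_l)$, and $\Lambda(\gamma_i,\gamma_j)$ for $i<j$. Let $S=\sum_{i,j}b_{ij}\gamma_i\gamma_j^T$ with $(b_{ij})$ alternating. Modulo $T$, the solutions $z\in U_0$ of $\ell(z)=S\eps(z)$ correspond bijectively to the solutions $(u,c)\in\F_2^{4t}\times\F_2^d$ of
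\begin{align*}
\sum_iu_i\,\gamma_i\cdot\eps(k_l)&=0&&(1\le l\le d),\\
\sum_jb_{ij}\Bigl(\sum_hu_h\Lambda(\gamma_h,\gamma_j)+\sum_lc_l\,\gamma_j\cdot\eps(k_l)\Bigr)&=u_i&&(1\le i\le4t).
\end{align*}
The correspondence is $z=\zeta(\sum u_i\gamma_i)+\sum c_lk_l$, with $u_i=\sum_jb_{ij}\gamma_j\cdot\eps(z)$. By \eqref{flip}, the array $d_D(R+S_\sigma+S'_{\sigma'})$ is thus a function of the Gram data alone, and this function depends only on $t$ and $d$.

The Gram data are asymptotically uniform. To see this, note that a random pair takes any given value with probability $O(1/L)$. So the $\pi\gamma_j$ are linearly independent with probability $1-o(1)$. Condition on $\gamma_1,\dots,\gamma_{j-1}$ with independent projections. Any nontrivial linear combination of the new entries is $\gamma_j\cdot\eps(z)$, where
\[
z=\zeta\pi\gamma+\sum_lc_lk_l,\qquad\gamma\in\langle\gamma_1,\dots,\gamma_{j-1}\rangle,\quad(\gamma,c)\ne0.
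\]
Then $z\notin T$, and $\ell(z)=\pi\gamma$ has weight at most $8t+2d$. So $z$ is balanced, and $|\E(-1)^{\gamma_j\cdot\eps(z)}|\le L^{-1/4}$. This proves the uniformity.

Now take an alternating $\nu\times\nu$ matrix $\Omega$ of corank $d$. Repeat the construction with $U_0=\cE=\F_2^\nu$, $T=0$, $\eps$ the identity, $\ell=\Omega$, any complement $\cE_1$, and uniform vectors $\gamma_j$. The array $\corank(\Omega+S_\sigma+S'_{\sigma'})$ is the same function of the Gram data. These are asymptotically uniform as $\nu\to\infty$, because $\gamma_j\cdot z$ is uniform for every $z\ne0$.

So the expectation in the statement has the same limit as the expectation in Lemma \ref{model} conditioned on $\corank\Omega=d$, for $\nu\equiv d\pmod2$. By \eqref{alt}, this limit is at most $2(5/8)^t/(2P_d)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{mix}]
If $R(a)$ is not $D$-realizable, then $\phi_D$ vanishes on its orbit. Otherwise $d_D(R(a))\le\dim K^+(R(a))$, by Lemma \ref{frozen}. Lemmas \ref{generic} and \ref{compare} bound the expectation by
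\[
O(2^{-d_1})+\max_{d\le d_1}\bigl((5/8)^t/P_d\bigr)^{1/4}+o(1).
\]
Let $H$, then $t$, and then $d_1$ tend to infinity.
\end{proof}

\section{Proofs of Theorem \ref{main} and Theorem \ref{ranks}}\label{send}

It remains to treat the parity of $d(a)$. Here we shift a variable by the periods of several factors, as in the method of Graham and Ringrose \cite{GR}.

\begin{proposition}\label{even}
We have $|\E\,1_{\cG^*}(a)(-1)^{d(a)}|\le\PP(a\notin\cG^*)+o(1)$.
\end{proposition}

\begin{proof}
Fix the class of $a$ modulo $M_w$ and the order of the $a_i$. There are $O(1)$ possibilities, and each is described by conditions on one or two coordinates. In Lemma \ref{parity}, the factors involving all of $a_1,a_2,a_3$ are
\[
\leg{a_1-a_3}{m_{12}}\leg{a_1-a_2}{m_{13}}\leg{a_2-a_1}{m_{23}}.
\]
By quadratic reciprocity, the product of the first two is constant for tame $a$ with the given class and order. Replace it by this constant, and weaken the condition $a\in\cG^*$ to the regularity of $a_2-a_3$. Over all classes and orders together, this costs at most $\PP(a\notin\cG^*)$. After fixing $a_4,\dots,a_n$, it suffices to show that
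\[
I=\E\leg{a_2-a_1}{m_{23}}G_1(a_2,a_3)G_2(a_1,a_3)G_3(a_1,a_2)=o(1),
\]
where $|G_i|\le1$ and $G_1$ vanishes unless $a_2-a_3$ is regular.

Apply Lemma \ref{box} in $a_2,a_3$, and H\"older's inequality in $a_1$. By positivity, we may then extend $a_1$ from $\cA$ to $[H]$. Write $m^{uv}$ for the value of $m_{23}$ at $(a_2^u,a_3^v)$. We obtain
\begin{equation}\label{I4}
|I|^4\ll(\log H)\,\E\prod_{u,v\in\{0,1\}}|G_1(a_2^u,a_3^v)|\cdot\Bigl|\E_{x\in[H]}\prod_{u,v\in\{0,1\}}\leg{a_2^u-x}{m^{uv}}\Bigr|.
\end{equation}
Let $p$ be the least medium prime dividing $m^{00}$. It divides another $m^{uv}$ with probability $O((\log H)/Y)$, and we discard this case.

Each $m^{uv}$ has two prime factors above $H^\delta$. So each of $m^{00}/p$, $m^{01}$, $m^{10}$, $m^{11}$ is a product of two integers at most $H^{1-\delta}$. Call the eight factors $b_1,\dots,b_8$; they are coprime to $p$. The inner product in \eqref{I4} is $\bigl(\frac{a_2^0-x}p\bigr)\prod_jF_j(x)$, where $|F_j|\le1$ and $F_j$ has period $b_j$.

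Replace $x$ by $x+\sum_jb_jh_j$ and average over $h\in[p]^8$. The error is $O(H^{\delta^2-\delta})$. Now $F_j$ does not depend on $h_j$. By Lemma \ref{box}, for each $x$ the $256$th power of the average over $h$ is at most
\[
\E_{s,s_1,\dots,s_8\in\F_p}\prod_{\omega\in\{0,1\}^8}\leg{s+\omega_1s_1+\dots+\omega_8s_8}p\ll p^{-1/2}.
\]
Here we used Weil's bound \cite[Chapter 11]{IK} when the $256$ shifts are distinct, which fails with probability $O(1/p)$. Since $p>Y$, we conclude that $|I|^4\ll(\log H)^2Y^{-1/512}=o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By the definition of $\phi$,
\[
1_{d=d_0}-P_{d_0}=\phi(d)+P_{d_0}(-1)^{d-d_0}.
\]
Propositions \ref{given} and \ref{even} therefore give
\[
\bigl|\PP(a_i\text{ distinct},\ d(a)=d_0)-P_{d_0}\bigr|\le2\,\PP(a\notin\cG^*)+o(1).
\]
The left side does not depend on $\delta$ or $w$. Let $H\to\infty$, and then apply Lemma \ref{good}.
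\end{proof}

\begin{proof}[Proof of Theorem \ref{ranks}]
We have $d(a)=\rank J_a(\Q)+\dim\Sha(J_a)[2]$. Parts (1)--(3) follow from Theorem \ref{main}, because $P_0+P_1>0.629$, $\sum_dP_d=1$ and $P_d\ll2^{-d(d-1)/2}$.

The curve has a rational point, so the Cassels--Tate pairing on $\Sha(J_a)$ is alternating \cite{PS}. Hence the $2$-torsion of the quotient of $\Sha(J_a)$ by its maximal divisible subgroup has even dimension. The corank of $\Sel_{2^\infty}(J_a)$ is therefore congruent to $d(a)$ modulo $2$. Part (4) now follows from Proposition \ref{even} and Lemma \ref{good}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BNS} L. Babai, N. Nisan and M. Szegedy, Multiparty protocols, pseudorandom generators for logspace, and time-space trade-offs, \emph{J. Comput. System Sci.} 45 (1992), 204--232.

\bibitem{BG} M. Bhargava and B. H. Gross, The average size of the 2-Selmer group of Jacobians of hyperelliptic curves having a rational Weierstrass point, in \emph{Automorphic Representations and $L$-functions}, Tata Inst. Fund. Res., 2013, 23--91.

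\bibitem{BS} M. Bhargava and A. Shankar, Binary quartic forms having bounded invariants, and the boundedness of the average rank of elliptic curves, \emph{Ann. of Math.} 181 (2015), 191--242.

\bibitem{Gow} W. T. Gowers, Hypergraph regularity and the multidimensional Szemer\'edi theorem, \emph{Ann. of Math.} 166 (2007), 897--946.

\bibitem{GR} S. W. Graham and C. J. Ringrose, Lower bounds for least quadratic non-residues, in \emph{Analytic Number Theory}, Progr. Math. 85, Birkh\"auser, 1990, 269--309.

\bibitem{HB} D. R. Heath-Brown, The size of Selmer groups for the congruent number problem, II, \emph{Invent. Math.} 118 (1994), 331--370.

\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc., 2004.

\bibitem{Kane} D. Kane, On the ranks of the 2-Selmer groups of twists of a given elliptic curve, \emph{Algebra Number Theory} 7 (2013), 1253--1279.

\bibitem{KMR1} Z. Klagsbrun, B. Mazur and K. Rubin, Disparity in Selmer ranks of quadratic twists of elliptic curves, \emph{Ann. of Math.} 178 (2013), 287--320.

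\bibitem{KMR2} Z. Klagsbrun, B. Mazur and K. Rubin, A Markov model for Selmer ranks in families of twists, \emph{Compos. Math.} 150 (2014), 1077--1106.

\bibitem{KPS} P. Koymans, C. Pagano and E. Sofos, Elliptic fibrations and $3\cdot2^k$, preprint, 2024.

\bibitem{KS} P. Koymans and A. Smith, Tamagawa ratios and unbounded Selmer moments, arXiv:2606.31649.

\bibitem{MS} F. J. MacWilliams and N. J. A. Sloane, \emph{The Theory of Error-Correcting Codes}, North-Holland, 1977.

\bibitem{MV} H. L. Montgomery and R. C. Vaughan, Exponential sums with multiplicative coefficients, \emph{Invent. Math.} 43 (1977), 69--82.

\bibitem{OAI} OpenAI, The quasi-Riemann hypothesis: a zero-free half-plane $\Re s>7/8$, preprint, 30 September 2026, \texttt{github.com/openai/math}.

\bibitem{PR} B. Poonen and E. Rains, Random maximal isotropic subspaces and Selmer groups, \emph{J. Amer. Math. Soc.} 25 (2012), 245--269.

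\bibitem{PS} B. Poonen and M. Stoll, The Cassels--Tate pairing on polarized abelian varieties, \emph{Ann. of Math.} 150 (1999), 1109--1149.

\bibitem{Sch} E. F. Schaefer, 2-descent on the Jacobians of hyperelliptic curves, \emph{J. Number Theory} 51 (1995), 219--232.

\bibitem{Sm1} A. Smith, $2^\infty$-Selmer groups, $2^\infty$-class groups, and Goldfeld's conjecture, arXiv:1702.02325.

\bibitem{Sm2} A. Smith, The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families II, arXiv:2207.05143.

\bibitem{SD} P. Swinnerton-Dyer, The effect of twisting on the 2-Selmer group, \emph{Math. Proc. Cambridge Philos. Soc.} 145 (2008), 513--526.

\bibitem{Yu} G. Yu, Average size of 2-Selmer groups of elliptic curves, I, \emph{Trans. Amer. Math. Soc.} 358 (2006), 1563--1584.

\end{thebibliography}

\end{document}
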